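# The Gaussian confidence radius from two moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chugg, Wang and Ramdas constructed dimension-free, time-uniform confidence spheres for the mean of conditionally sub-Gaussian random vectors. We remove the sub-Gaussian assumption. Suppose only that the conditional covariances have trace at most $T$ and operator norm at most $\sigma^2$. We give an explicit estimator whose error is at most
$$(1+o(1))\Big(\sqrt{T/n}+\sigma\sqrt{2\log(1/\delta)/n}\Big)$$
with probability $1-\delta$, whenever $\log(1/\delta)=o(n)$. Neither constant can be lowered, and no relation is required between $\delta$ and the dimension or effective rank. Even for independent data, such a bound was previously known only in two extreme regimes. We also obtain a time-uniform version with the classical iterated-logarithm constant.

## 1. Introduction

### 1.1 Setting

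Let $X_1,X_2,\dots\in\mathbb R^d$ be adapted to a filtration $(\mathcal F_t)$, and write $\mathbb E_{t-1}$ for expectation given $\mathcal F_{t-1}$. We always assume $\mathbb E_{t-1}X_t=\mu$. The Euclidean norm is $|\cdot|$ and the operator norm is $\|\cdot\|$.

We are given numbers $T\ge\sigma^2>0$, and we use one of two assumptions.

* **(C)** Almost surely, each conditional covariance $\mathbb E_{t-1}(X_t-\mu)(X_t-\mu)^\top$ has trace at most $T$ and norm at most $\sigma^2$.
* **(R)** The same bounds hold for the raw second moments $\mathbb E_{t-1}X_tX_t^\top$.

The conditional laws may otherwise depend arbitrarily on the past. Put
$$r=T/\sigma^2,\qquad L=\log(1/\delta),\qquad G(L)=\sqrt T+\sigma\sqrt{2L}.$$

### 1.2 Previous results

**Sub-Gaussian data.** Conditionally $\Sigma$-sub-Gaussian vectors satisfy (C) with $T=\operatorname{tr}\Sigma$ and $\sigma^2=\|\Sigma\|$. For such vectors, Chugg, Wang and Ramdas [1, Cor. 2.5] bound the error of the sample mean at time $n$ by the classical Gaussian radius $G(L)/\sqrt n$. They also prove [1, Thm. 2.3] that with probability $1-\alpha$, for all $t$,
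$$|\bar X_t-\mu|\le1.21\sqrt{T/t}+1.682\,\sigma\sqrt{\ell_t/t},\qquad \ell_t=\log\frac{1.65}{\alpha}+2\log(\log_2t+1).\tag{1}$$

**Two moments, martingale dependence.** The time-uniform radius of [1, Thm. 3.8] has order $\sqrt{T\ell_t/t}$, so the trace multiplies the confidence term. Whitehouse, Chugg, Martinez-Taboada and Ramdas [2] obtain the same order with central moments. For scalar data with more than two moments, Ramdas and Martinez-Taboada [3] obtain the sharp iterated-logarithm constant and adapt to the variance.

**Two moments, i.i.d. data, fixed $n$.** The known radii are the following multiples of $G(L)/\sqrt n$, subject to sample-size conditions.

| Source | Factor | Regime |
|---|---|---|
| Lugosi–Mendelson [4]; Hopkins [5] | large constant | all |
| Catoni–Giulini [6] with Jung's theorem (see [8]) | $(1+o(1))\sqrt{2d/(d+1)}$ | all |
| Lee–Valiant [7] | $1+o(1)$ | $r\gg L^2$ |
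| Gupta–Hopkins–Price [8] | $(1-\tau)\sqrt{2d/(d+1)}$, some $\tau>0$ | $2\le d\ll L$ |
| Lee–Mathashery–Valiant–Wang (as reported in [9]) | $1+o(1)$ | $d^2\log L\ll L$ |
| Rubtsov [9] | $1+o(1)$ | $d\ll L$ |

The last three rows restrict the ambient dimension $d$, not just the effective rank $r$. Gupta, Hopkins and Price ask whether the Gaussian radius can be matched up to a factor $1+o(1)$.

### 1.3 New results

**Theorem 1.** Let $\delta\le1/2$ and $n\ge30^3L$. There is an estimator $\hat\mu$, computed from $X_1,\dots,X_n$ and $(T,\sigma,\delta)$, such that under (C), with probability at least $1-\delta$,
$$|\hat\mu-\mu|\le\Big(1+40(L/n)^{1/3}\Big)\frac{\sqrt T+\sigma\sqrt{2L}}{\sqrt n}.$$

This answers the question of [8] in every regime. To my knowledge it is new even for i.i.d. data when $L\lesssim r\lesssim L^2$, and when $r\ll L\lesssim d$.

For $\alpha\in(0,1)$ and $j=\lfloor\log_2t\rfloor$, define
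$$\lambda_j=\log\frac{3(j+2)\log^2(j+2)}{\alpha},\qquad L_t=\lambda_j+\log(2\lambda_j).$$

**Theorem 2.** There are estimators $\hat\mu_t$, computed from $X_1,\dots,X_t$, such that under (C), with probability at least $1-\alpha$, simultaneously for all $t$ with $t\ge2\cdot30^3L_t$,
$$|\hat\mu_t-\mu|\le\Big(1+\frac1{L_t}\Big)\Big(1+51(L_t/t)^{1/3}\Big)\frac{\sqrt T+\sigma\sqrt{2L_t}}{\sqrt t}.$$

The hypothesis is weaker than that of (1), and the radius is smaller for all $t\ge t_0(\alpha)$, whatever $T,\sigma,d$ are. As $t\to\infty$ the radius is asymptotic to $\sigma\sqrt{2\log\log t/t}$. In (1) the corresponding constant is about $2.38$ rather than $\sqrt2$.

Under (R) no minimum sample size is needed.

**Theorem 3.** Assume (R).

(a) There are estimators $m_t$ such that with probability at least $1-\alpha$, for all $t\ge1$,
$$|m_t-\mu|\le\tfrac2{\sqrt3}\sqrt{T/t}+\tfrac32\,\sigma\sqrt{\ell_t/t}.$$

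(b) For every $n\ge1$ and $\delta\le1/2$ there is an estimator $m_n$ such that with probability at least $1-\delta$,
$$|m_n-\mu|\le\Big(1+\frac1{2\sqrt n}\Big)\frac{G(L)}{\sqrt n}.$$

Both constants in (a) are smaller than those in (1), since $2/\sqrt3<1.16$.

**Sharpness and limitations.** For i.i.d. $N(\mu,\sigma^2I_d)$ data, the minimax radius is $\sigma\sqrt{\chi^2_{d,1-\delta}/n}$; see, for example, [9, §7]. This is asymptotic to $G(L)/\sqrt n$ when $d/L\to0$ and when $d/L\to\infty$. Hence neither constant in $G$ can be lowered. The condition $L=o(n)$ is necessary for a factor $1+o(1)$ under (C), already for $d=1$ [9, Thm. 2].

When $r\asymp L$, the benchmark $G$ exceeds the exact Gaussian quantile by a constant factor, and we do not determine the exact minimax radius there. Like [1, 6, 8] and unlike [7, 9], we use known moment bounds. The numerical constants in Theorems 1 and 2 are large and have not been optimized.

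**Method.** We maintain an estimate $m$ and a matrix $H$, as in a Kalman filter. Each observation is shrunk according to a predictable quadratic form, chosen so that the spectrum of $H$ stays in a prescribed interval. This yields a confidence ellipsoid. When needed, a final portion of the data is spent only on its long axes, which rounds it to a ball.

The argument combines an inequality of Delyon [10] with a barrier in the spirit of Batson, Spielman and Srivastava [11]. Weights defined by a quadratic form, fitted offline, also appear in [9] and its predecessors.

By scaling, all proofs take $\sigma=1$ and $T=r$. In Sections 2–4 we assume (R), and $\mu$ may be any $\mathcal F_0$-measurable vector.

## 2. The filter

For $x\in[0,1)$ let
$$\phi(x)=-\log(1-x)-x.$$
This function is nonnegative, increasing and convex, and $1+\phi'(x)=1/(1-x)$.

A *window* is a pair $(f,s)$ of positive numbers. A symmetric matrix $H$ *lies in* the window if its spectrum is contained in $[f,f+s)$. For such $H$ define
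$$\psi_{f,s}(h)=\tfrac13\phi\Big(\frac{h-f}{s}\Big),\qquad F_{f,s}(z,H)=\tfrac12z^\top H^{-1}z+\operatorname{tr}\psi_{f,s}(H).$$
Then
$$F_{f,s}(z,H)\ge\frac{|z|^2}{2(f+s)}.\tag{2}$$

The key estimate is deterministic. It shows that, after shrinkage, an arbitrary observation multiplies $e^F$ by at most a quadratic polynomial.

**Lemma 4.** Let $M$ lie in a window $(f,s)$ with $s\le f/3$. For $\xi\in\mathbb R^d$ put
$$a=\xi^\top M^{-1}\xi,\qquad b=\xi^\top\big((f+s)I-M\big)^{-1}\xi,\qquad q=\frac a6+\frac b9,$$
$$\kappa=\frac1{3(1+q)^2-a},\qquad w=3(1+q)\kappa,\qquad H^+=M+\kappa\xi\xi^\top.$$
Then $\kappa>0$ and $H^+$ lies in the same window. Moreover, for every $\zeta\in\mathbb R^d$, with $v=\zeta^\top M^{-1}\xi$,
$$\exp F_{f,s}(\zeta+w\xi,H^+)\le\Big(1+q+v+\frac{v^2}3\Big)\exp F_{f,s}(\zeta,M).$$

*Proof.* Each eigenvalue $h$ of $M$ satisfies $f+s-h\le s\le h/3$. Hence $b\ge3a$, and so $a\le2q$. Put
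$$\omega=\frac1{1+q},\qquad\varepsilon=\frac{a\omega^2}3,\qquad\rho=1-3q\omega^2=(1+q^3)\,\omega^3.$$
Then $\varepsilon\le\frac23q\omega^2\le\frac16$. Therefore $\kappa>0$, and
$$y:=\kappa a=\frac{\varepsilon}{1-\varepsilon}\le\frac15,\qquad\kappa=\frac{\omega^2(1+y)}3,\qquad w=\omega(1+y).$$
Also $0<\rho\le1-\frac92\varepsilon$, which gives $1/\rho\ge1+\frac92y$.

*The barrier term.* Using $b=9q-\frac32a$, and $e^x\le1+x+x^2$ on $[0,1]$,
$$1-\kappa b=\rho(1+y)+\frac y2\ \ge\ \rho\Big(1+\frac32y+\frac94y^2\Big)\ \ge\ \omega^3e^{3y/2}>0.$$
Thus $H^+\prec(f+s)I$, and clearly $H^+\succeq fI$. We also have $|\xi|^2/(3s)\ge|\xi|^2/f\ge a$. By the matrix determinant lemma,
$$\operatorname{tr}\psi_{f,s}(H^+)-\operatorname{tr}\psi_{f,s}(M)=-\frac13\log(1-\kappa b)-\frac{\kappa|\xi|^2}{3s}\le\log(1+q)-\frac32y.\tag{3}$$

*The quadratic term.* The Sherman–Morrison formula gives
$$(H^+)^{-1}=M^{-1}-\frac{\omega^2}3M^{-1}\xi\xi^\top M^{-1},\qquad(H^+)^{-1}\xi=\frac{M^{-1}\xi}{1+y}.$$
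Since $w^2a/(1+y)=3y$, it follows that
$$\tfrac12(\zeta+w\xi)^\top(H^+)^{-1}(\zeta+w\xi)=\tfrac12\zeta^\top M^{-1}\zeta+\omega v-\frac{\omega^2v^2}6+\frac32y.\tag{4}$$

By (3) and (4), $e^F$ is multiplied by at most $(1+q)\exp(\omega v-\omega^2v^2/6)$.

Delyon's inequality states that $e^{x-x^2/6}\le1+x+x^2/3$ for all real $x$. Indeed, $\log(1+x+x^2/3)-x+x^2/6$ vanishes at $0$ and has derivative $x^3/(9+9x+3x^2)$. So the multiplier is at most $1+q+v+\omega v^2/3$, and $\omega\le1$. ∎

**Definition.** Let $(f,s)$ and $(f',s')$ be windows with $s'\le f'/3$, and let $c\ge0$. A *step of cost $c$* from $(f,s)$ to $(f',s')$ is a pair of continuous real functions $K,M$ on $[f,f+s)$ such that for every $h$:

* (i) $M(h)\in[f',f'+s')$;
* (ii) $M(h)\ge(1-K(h))^2h+\frac23K(h)^2$;
* (iii) $\psi_{f',s'}(M(h))+(B(h)-c)_+\le\psi_{f,s}(h)$, where
$$B(h)=K(h)^2\Big(\frac1{6M(h)}+\frac1{9(f'+s'-M(h))}\Big).$$

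A step updates a state $(m,H)$, with $H$ in $(f,s)$, using an observation $X$. Form the commuting matrices $K=K(H)$ and $M=M(H)$ by functional calculus, and let $\xi=KX$. Compute $\kappa$ and $w$ as in Lemma 4 for the window $(f',s')$. The new state is
$$m^+=(I-K)m+w\xi,\qquad H^+=M+\kappa\xi\xi^\top.$$
This update does not involve $\mu$, and it requires one eigendecomposition.

**Proposition 5.** Suppose $(m,H)$ is $\mathcal F_{t-1}$-measurable and a step of cost $c$ is applied with $X=X_t$. Then
$$\mathbb E_{t-1}\exp F_{f',s'}(m^+-\mu,H^+)\le\exp\big(F_{f,s}(m-\mu,H)+cr\big).$$

*Proof.* Put $z=m-\mu$, $\zeta=(I-K)z-K\mu$ and $\theta=M^{-1}\zeta$. Then $m^+-\mu=\zeta+w\xi$. In Lemma 4 we have $v=\langle K\theta,X\rangle$ and $q=X^\top B(H)X$.

By that lemma, (R) and $1+x\le e^x$, the logarithm of the left side is at most
$$\Big[\tfrac12\zeta^\top M^{-1}\zeta+\langle\theta,K\mu\rangle+\tfrac13|K\theta|^2\Big]+\Big[\operatorname{tr}\psi_{f',s'}(M)+\mathbb E_{t-1}q\Big].$$

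Since $\frac12\zeta^\top M^{-1}\zeta=\langle\theta,\zeta\rangle-\frac12\theta^\top M\theta$, the first bracket equals
$$\langle\theta,(I-K)z\rangle-\tfrac12\theta^\top\big(M-\tfrac23K^2\big)\theta.$$
Put $\vartheta=(I-K)\theta$. By (ii), this is at most $\langle\vartheta,z\rangle-\frac12\vartheta^\top H\vartheta\le\frac12z^\top H^{-1}z$.

Next, $B(H)\preceq cI+(B(H)-cI)_+$. Apply the trace bound in (R) to the first summand and the norm bound to the second. This gives
$$\mathbb E_{t-1}q\le cr+\operatorname{tr}(B(H)-cI)_+.$$
Summing (iii) over the eigenvalues of $H$ bounds the second bracket by $\operatorname{tr}\psi_{f,s}(H)+cr$. ∎

## 3. Two kinds of steps

**Lemma 6 (averaging).** Let $\beta>0$, and let $(g_t)_{t\ge1}$ be nondecreasing with $0<g_t\le(\beta+t)/3$. Put
$$f_t=\frac{\beta+t}{t^2},\qquad s_t=\frac{g_t}{t^2},\qquad c_t=\frac1{6(\beta+t)}+\frac1{9g_t}.$$
There are states $(m_t,H_t)$, computed from $X_1,\dots,X_t$, such that $H_t$ lies in $(f_t,s_t)$ and
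$$\exp\Big(F_{f_t,s_t}(m_t-\mu,H_t)-r\sum_{i\le t}c_i\Big),\qquad t\ge1,$$
is a nonnegative supermartingale with expectation at most $1$.

*Proof.* For $t=1$, start from $(0,f_0I)$ in any window $(f_0,s_0)$, and use $K\equiv1$ and $M\equiv\beta+1$. This is a step of cost $c_1$, and its output does not depend on $f_0$. The initial value of $F$ is $|\mu|^2/(2f_0)\le1/(2f_0)$. Letting $f_0\to\infty$ in Proposition 5 gives the expectation bound at $t=1$.

For $t\ge2$, write $h=(\beta+t-1+y)/(t-1)^2$ with $0\le y<g_{t-1}$. Define
$$K(h)=\frac1t,\qquad M(h)=\frac{\beta+t+y'}{t^2},\qquad y'=\big(y-\tfrac13\big)_+.$$
Condition (i) is immediate. Condition (ii) holds because its right side is $(\beta+t+y-\frac13)/t^2$. Further,
$$B(h)=\frac1{6(\beta+t+y')}+\frac1{9(g_t-y')}\le c_t+\frac1{9g_t}\phi'(y'/g_t).$$
If $y'=0$, the left side of (iii) is zero. Otherwise $y=y'+\frac13$, and by convexity three times the left side is at most
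$$\phi(y'/g_t)+\frac1{3g_t}\phi'(y'/g_t)\le\phi(y/g_t)\le\phi(y/g_{t-1}).$$
So this is a step of cost $c_t$, and Proposition 5 applies. ∎

By (2) and Ville's inequality, with probability at least $1-e^{-L}$,
$$t^2|m_t-\mu|^2\le(\beta+t+g_t)\Big(2L+2r\sum_{i\le t}c_i\Big)\qquad\text{for all }t\ge1.\tag{5}$$

When $r\gg L$, the width of the window costs a constant factor in (5). The next lemma closes the window at no cost in $r$.

**Lemma 7 (rounding).** Let $p$ be real and let $j$ be an integer with $1\le j\le p/3$. There is a step of cost $0$ from $\big(\frac1p,\frac{j+1}{p^2}\big)$ to $\big(\frac1p,\frac j{p^2}\big)$.

*Proof.* The target window satisfies $s'\le f'/3$ because $j\le p/3$. Write $h=\frac1p+\frac{(j+1)x}{p^2}$ with $x\in[0,1)$, and define
$$K(h)=\frac xp,\qquad M(h)=\frac1p+\frac{jx_1}{p^2},\qquad x_1=x-\frac xj\Big(1-\frac23x\Big).$$
Since $0\le x_1\le x$, condition (i) holds. Condition (ii) follows from
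$$p^2\Big(M-(1-K)^2h-\tfrac23K^2\Big)=\frac{x^2}p\Big(2j+1-\frac{(j+1)x}p\Big)\ge0.$$

For (iii), use $M\ge1/p$ and $p\ge3j$ to get
$$3B(h)\le\frac{x^2}{2p}+\frac{x^2}{3j(1-x_1)}\le\frac{x^2}{2j}+\frac{x^2}{3j}\phi'(x_1).$$
Put $x_2=x_1+\frac{x^2}{3j}=x-\frac{x(1-x)}j$. By convexity,
$$\phi(x_1)+3B(h)\le\phi(x_2)+\frac{x^2}{2j}.$$
Finally $1-x_2=(1-x)(1+x/j)$, so
$$\phi(x)-\phi(x_2)=\log\Big(1+\frac xj\Big)-\frac{x(1-x)}j\ge\frac{x^2}j-\frac{x^2}{2j^2}\ge\frac{x^2}{2j}.$$
Hence $\phi(x_1)+3B(h)\le\phi(x)$, which is (iii). ∎

## 4. Proof of Theorem 3

**Part (a).** We use stitching, as in [12] and [1]. For each $j\ge0$, run Lemma 6 from time $1$ with
$$L=\log\frac{1.65(j+1)^2}\alpha,\qquad U=2^{j+1/2}\sqrt{\frac{2r}{3L}},\qquad\beta=\frac{3U}4,\qquad g_t\equiv\frac U4.$$
Report this run when $2^j\le t<2^{j+1}$. The failure probabilities in (5) sum to at most $\alpha$.

Here $2c_i\le1/\beta$. Put $u=t/2^{j+1/2}$, so that $u+1/u\le3/\sqrt2$. Then (5) gives
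$$t|m_t-\mu|^2\le\frac{4r}3+2L+\sqrt{\frac{8rL}3}\Big(u+\frac1u\Big)\le\frac{4r}3+2L+2\sqrt{3rL}\le\Big(\frac2{\sqrt3}\sqrt r+\frac32\sqrt L\Big)^2.$$
Since $L\le\ell_t$, this proves (a).

**Part (b).** Write $G=\sqrt r+\sqrt{2L}$. Assumption (R) implies $|\mu|\le1$, so if $G\ge\sqrt n$ we output $0$. Otherwise put
$$\gamma=\frac{\sqrt{2L}}G,\qquad\Lambda=\frac\gamma{1-\gamma},\qquad p=\gamma n>\sqrt{2Ln}\ge\sqrt n.$$
We construct $m_n$ with
$$\mathbb E\exp\Big(\frac{p^2}{2(p+1)}|m_n-\mu|^2\Big)\le e^{r\Lambda/2}.\tag{6}$$
This suffices. Indeed, by Markov's inequality, with probability at least $1-\delta$,
$$|m_n-\mu|^2\le\Big(1+\frac1p\Big)\frac1n\Big(\frac{2L}\gamma+\frac r{1-\gamma}\Big)=\Big(1+\frac1p\Big)\frac{G^2}n,$$
and $\sqrt{1+1/p}\le1+1/(2\sqrt n)$.

*Case $\gamma\le3/5$.* Let $J=\lceil p/3\rceil$ and $N=n-J+1$. Then $N>n-p/3>p$. Run Lemma 6 up to time $N$ with
$$\beta=N(N-p)/p,\qquad g_t=(\beta+t)/3.$$
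The window at time $N$ is $(\frac1p,\frac1{3p})$. Since $2c_t=1/(\beta+t)$,
$$2\sum_{t\le N}c_t\le\log\frac N{N-p}\le\log\frac{1-\gamma/3}{1-4\gamma/3}\le\frac\gamma{\sqrt{(1-\gamma/3)(1-4\gamma/3)}}\le\Lambda.$$
The third inequality is $\log(x/y)\le(x-y)/\sqrt{xy}$ for $x\ge y>0$. The fourth holds because
$$(1-\gamma/3)(1-4\gamma/3)-(1-\gamma)^2=\gamma/3-5\gamma^2/9\ge0.$$

Now widen the window to $(1/p,J/p^2)$, which can only decrease $F$. Use the remaining $J-1$ observations for the steps of Lemma 7 with $j=J-1,\dots,1$. These steps have cost $0$ and end in the window $(1/p,1/p^2)$. Proposition 5 and (2) give (6).

*Case $\gamma>3/5$.* Put $U=n/\Lambda$. Run Lemma 6 up to time $n$ with
$$\beta=2U/3,\qquad g_t=\tfrac13\min(\beta+t,U).$$
Then $f_n+s_n\le(U+n)/n^2=1/p$. Put $\tau=\Lambda+\frac23>2$, so that $\beta+n=\tau U$. We have
$$2\sum_{t\le n}c_t\le\int_{2U/3}^{\tau U}\Big(\frac1{3y}+\frac2{3\min(y,U)}\Big)dy=\Lambda+\log\frac32-\frac{\tau-\log\tau}3\le\Lambda,$$
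because $(\tau-\log\tau)/3\ge(2-\log2)/3>0.43>\log\frac32$. Lemma 6 and (2) give (6). ∎

## 5. Proof of Theorem 1

We centre the data at a rough pilot estimate, as in [2, 7, 8]. The pilot is the standard spectral filter of robust statistics [13] applied to block means. We prove the guarantee needed under martingale dependence.

**Lemma 8.** Let $Y_1,\dots,Y_k$ have conditional mean $\mu$ and satisfy (C) with $\sigma=1$ and $T=r$. If $k\ge12L'>0$, there is an estimator $\tilde\mu$ such that with probability at least $1-e^{-L'}$,
$$|\tilde\mu-\mu|^2\le24(1+r/L').$$

*Proof.* **A good subset.** This construction is used only in the analysis. Put $y_j=Y_j-\mu$, $u_j=48r+4j$ and $A_0=0$. Define recursively
$$b_j=y_j^\top(u_jI-A_{j-1})^{-1}y_j.$$
If $b_j\le1/2$, call $j$ *good* and set $A_j=A_{j-1}+y_jy_j^\top$. Otherwise call $j$ *bad* and set $A_j=A_{j-1}$. By induction $0\preceq A_j\prec u_jI$. Let
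$$\Phi_j=\#\{\text{bad }i\le j\}-\log\det(I-A_j/u_j),\qquad D_j=\operatorname{tr}\big[(u_jI-A_{j-1})^{-1}-u_j^{-1}I\big].$$

The function $u\mapsto-\log\det(I-A_{j-1}/u)$ is convex on $[u_{j-1},u_j]$, with derivative $-D_j$ at $u_j$. Also $-\log(1-b)\le2b$ on $[0,\frac12]$. Hence
$$\Phi_j-\Phi_{j-1}\le-4D_j+\min(2b_j,1).$$
The matrix defining $D_j$ is positive semidefinite, so (C) gives $\mathbb E_{j-1}b_j\le r/u_j+D_j$. Using $e^x\le1+2x$ on $[0,1]$, we obtain
$$\mathbb E_{j-1}e^{\Phi_j-\Phi_{j-1}}\le e^{4r/u_j}\le e^{1/12}.$$
Thus, with probability at least $1-e^{-L'}$, there are at most $k/12+L'\le k/6$ bad indices. We work on this event. With $u=u_k$, we also have
$$\sum_{j\text{ good}}y_jy_j^\top\preceq uI.\tag{7}$$

**The estimator.** Start with weights $w_j=1$, and repeat the following.

1. Let $\tilde\mu$ be the weighted mean of the $Y_j$. Let $\lambda$ be the top eigenvalue of $\sum_jw_j(Y_j-\tilde\mu)(Y_j-\tilde\mu)^\top$, with unit eigenvector $e$.
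2. If $\lambda\le4u$, output $\tilde\mu$.
3. Otherwise put $\tau_j=\langle e,Y_j-\tilde\mu\rangle^2$, and multiply each positive $w_j$ by $1-\tau_j/\max_{i:w_i>0}\tau_i$.

Each update sets a positive weight to zero, so there are at most $k$ updates.

We show by induction that the good weight removed never exceeds the bad weight removed. While this holds, the remaining good and bad weights satisfy $W_g\ge2k/3$ and $W_b\le k/6\le W_g/4$.

Let $\mu_g$ be the weighted mean of the good points, and note that $W_g(\mu_g-\tilde\mu)=-\sum_{\text{bad}}w_j(Y_j-\tilde\mu)$. Cauchy–Schwarz and (7) give
$$W_g|\mu_g-\mu|^2\le u,\qquad W_g|\mu_g-\tilde\mu|^2\le\frac{W_b}{W_g}\lambda\le\frac\lambda4.\tag{8}$$
The weighted scatter of the good points about $\mu_g$ is at most their scatter about $\mu$. So if $\lambda>4u$,
$$\sum_{\text{good}}w_j\tau_j\le u+W_g|\mu_g-\tilde\mu|^2\le\frac\lambda2=\frac12\sum_jw_j\tau_j.$$
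The update therefore removes at least as much bad weight as good weight, which completes the induction.

At termination, (8) gives
$$|\tilde\mu-\mu|^2\le4u/W_g\le6u/k=24+288r/k\le24(1+r/L').\qquad∎$$

**Proof of Theorem 1.** Put
$$\eta=(L/n)^{1/3}\le\tfrac1{30},\qquad L'=L/\eta>20,\qquad k=\lceil12L'\rceil.$$
Split the first $n_0=k\lceil1/\eta\rceil$ observations into $k$ consecutive blocks of equal length. Then
$$n_0\le12.05L'\cdot\frac{31}{30\eta}\le12.5\,\eta n.$$

By orthogonality of martingale differences, the block means multiplied by $\sqrt{\lceil1/\eta\rceil}$ satisfy (C) for the block filtration. Lemma 8, rescaled, gives an $\mathcal F_{n_0}$-measurable $\tilde\mu$ for which the event
$$E=\{|\tilde\mu-\mu|^2\le\Delta^2\},\qquad\Delta^2=24\eta+24\eta^2r/L,$$
has probability at least $1-e^{-L/\eta}$.

Conditionally on $E$, the vectors $X_t-\tilde\mu$ for $t>n_0$ have conditional mean $\mu-\tilde\mu$. They satisfy (R) with $T'=r+\Delta^2$ and $\sigma'^2=1+\Delta^2$. Apply Theorem 3(b) to the $n-n_0$ such vectors with failure probability $e^{-(1+\eta)L}$, and add $\tilde\mu$ to the result. This defines $\hat\mu$.

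Since $L\ge\log2$, the total failure probability is at most
$$e^{-L/\eta}+e^{-(1+\eta)L}\le\delta\big(2^{1-1/\eta}+2^{-\eta}\big)\le\delta\big(\tfrac\eta2+1-\tfrac\eta2\big)=\delta.$$

It remains to bound the radius. From $r\ge1$ and $L\ge\log2$,
$$\sqrt{T'}\le(1+12\eta)\sqrt r,\qquad\sigma'\sqrt{2L}\le(1+12\eta)\sqrt{2L}+7\eta\sqrt r.$$
Hence
$$\sqrt{T'}+\sigma'\sqrt{2(1+\eta)L}\le(1+\eta/2)(1+19\eta)\,G(L).$$
Also $\sqrt{n/(n-n_0)}\le(1-12.5\eta)^{-1/2}\le1+10\eta$ and $n-n_0\ge n/2\ge\eta^{-2}$. The radius is therefore at most $G(L)/\sqrt n$ times
$$(1+\eta/2)^2(1+19\eta)(1+10\eta)\le1+40\eta.$$
The bounds by $1+10\eta$ and $1+40\eta$ follow from convexity in $\eta$, by checking $\eta=0$ and $\eta=1/30$. ∎

The whole estimator uses at most $n+1$ eigendecompositions of $d\times d$ matrices.

## 6. Proof of Theorem 2

We refine the doubling argument of Duchi and Haque [14]. For $j\ge0$ we have $\lambda_j>1$. Put $N_j=\lceil\lambda_j\rceil\le2\lambda_j$ and
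$$n_{j,i}=\big\lceil2^j(1+i/N_j)\big\rceil,\qquad0\le i<N_j.$$
Apply Theorem 1 with $L=\lambda_j+\log(2\lambda_j)$ at every $n_{j,i}$ that is at least $30^3L$. The total failure probability is at most
$$\sum_{j\ge0}e^{-\lambda_j}=\frac\alpha3\sum_{k\ge2}\frac1{k\log^2k}\le\frac\alpha3\Big(\frac1{2\log^22}+\frac1{\log2}\Big)<\alpha.$$

Let $2^j\le t<2^{j+1}$ with $t\ge2\cdot30^3L_t$. Take the largest $i$ with $2^j(1+i/N_j)\le t$, and put $n=n_{j,i}$. Then
$$n\le t\le(1+1/\lambda_j)\,n\le2n.$$
In particular $n\ge30^3L_t$. Let $\hat\mu_t$ be the estimator computed at time $n$. Outside the failure event,
$$|\hat\mu_t-\mu|\le\sqrt{1+1/\lambda_j}\,\Big(1+40(2L_t/t)^{1/3}\Big)\frac{G(L_t)}{\sqrt t}.$$
Finally $40\cdot2^{1/3}<51$, and $\sqrt{1+1/\lambda_j}\le1+1/(2\lambda_j)\le1+1/L_t$ because $L_t\le2\lambda_j$. ∎
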